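\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Hel}{\operatorname{Hel}^2}
\newcommand{\la}{\lessapprox}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Fluctuations of the number of nodal domains]{Fluctuations of the number of nodal domains of random spherical harmonics: the Bogomolny--Schmit upper bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of nodal domains of a Gaussian spherical harmonic of degree $\ell$ has variance $O(\ell^{2+\varepsilon})$ for every $\varepsilon>0$. This is the upper bound predicted by the percolation model of Bogomolny and Schmit. We also show that, with overwhelming probability, there are only $O(\ell^{3/4+\varepsilon})$ nodal lines of macroscopic diameter.
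\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Nodal domains of random spherical harmonics}
Let $\{Y_{\ell m}\}_{|m|\le\ell}$ be a real orthonormal basis of the spherical harmonics of degree $\ell$ on the unit sphere $\mathcal S^2$, and let
$$f(x)=f_\ell(x)=\sqrt{\frac{4\pi}{2\ell+1}}\sum_{m=-\ell}^{\ell}a_mY_{\ell m}(x)$$
with independent standard Gaussian coefficients. The covariance of $f$ is the Legendre polynomial $P_\ell(x\cdot y)$, so its law is invariant under all isometries. We study the number $N=N(f_\ell)$ of nodal domains, that is, of connected components of $\mathcal S^2\setminus f^{-1}(0)$.

Bogomolny and Schmit \cite{BS} proposed that these domains behave like the clusters of critical percolation on about $\ell^2$ sites. Their model predicts that the mean and the variance of $N$ both have order $\ell^2$. For the mean this was proved by Nazarov and Sodin \cite{NS1}. They state the prediction for the variance in \cite{NS3} as
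\begin{equation}\label{BSpred}
\ell^{2-\varepsilon}<\Var N(f_\ell)<\ell^{2+\varepsilon}.
\end{equation}
They prove there a lower bound $\ell^{\sigma}$ for some $\sigma>0$, and note the upper bound $O(\ell^{4-2/15})$ that follows from \cite{NS1}.

Much more is known for local quantities. The nodal length was treated by Wigman \cite{W}. Motivated by the percolation model, Cammarota and Wigman \cite{CW} proved that the number of critical points has variance $\frac1{27\pi^2}\ell^2\log\ell+O(\ell^2)$. These results rest on Kac--Rice formulas, which do not exist for $N$. For component counts there are variance lower bounds at non-zero levels of the random plane wave \cite{BMM1}, and limit theorems for fields with fast decay of correlations \cite{BMM2,M}. The latter do not apply to $f$, whose correlations oscillate and decay only like the inverse square root of the distance.

\subsection{Statement of the main results}
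We prove the upper bound in \eqref{BSpred}.

\begin{theorem}\label{th1}
For every $\varepsilon>0$,
$$\Var N(f_\ell)=O_\varepsilon(\ell^{2+\varepsilon}).$$
\end{theorem}

The proof needs a bound for the number of long nodal lines, a quantity asked about in \cite{NS2}. The nodal length is $O(\ell)$, so there are $O(\ell)$ lines of macroscopic diameter. The next theorem improves this to $O(\ell^{3/4+\varepsilon})$.

\begin{theorem}\label{th2}
For all $\varepsilon,B>0$ the following holds with probability $1-O(\ell^{-B})$. For every $\delta\in[1/\ell,\pi]$, every spherical cap of radius $\delta$ meets at most $\ell^\varepsilon(\ell\delta)^{3/4}$ pairwise disjoint arcs of $f_\ell^{-1}(0)$ of diameter at least $\delta$.
\end{theorem}

\begin{remark}
We do not address the lower bound in \eqref{BSpred}. Nor does Theorem \ref{th1} decide between the order $\ell^2$ of the percolation model and the order $\ell^2\log\ell$ found in \cite{CW} for critical points. We do not expect the exponent $3/4$ to be sharp.
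\end{remark}

\subsection{Nodal lines and communication}
The proofs use no crossing or arm estimates from percolation theory. Like \cite{NS1}, the proof of Theorem \ref{th2} uses Gaussian isoperimetry and the stability of nodal lines away from almost singular points. Suppose that $M$ long horizontal lines are not too unlikely. Then some harmonic with $M$ horizontal lines is close to one with $M$ vertical lines. Passing from one to the other requires about $M^2$ changes of topology, and only $\ell^{3/2}$ are available.

For Theorem \ref{th1} we decompose $f$ into wave packets travelling along great circles. Two distant regions are correlated only through the packets that visit both. We must therefore bound the response of the nodal count to a narrow bundle of almost parallel packets. To do so we divide a region into parallel strips and give the packets of each strip to a different player. The players can follow a nodal line while exchanging only $O(\log\ell)$ bits each time it changes strip, and Theorem \ref{th2} limits the number of such changes. Inequalities from communication complexity then bound the response.

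These inequalities are not new in substance. Lemma \ref{twoparty} is a variant of the inequality of Hadar, Liu, Polyanskiy and Shayevitz \cite{HLPS}. Our use of the Hellinger distance follows \cite{BJKS}, and \eqref{jayram} is due to Jayram \cite{J}. The procedure for following loops is the election algorithm of Chang and Roberts \cite{CR}. Section \ref{secocc} uses a two-ends argument in the manner of Wolff \cite{Wo}.

\subsection{Conventions}
Fix a small $\varepsilon>0$, let $\ell$ be large, and put $K=\lceil\ell^\varepsilon\rceil$. We write $X\la Y$ if $X\le C_\varepsilon K^CY$ with an \emph{absolute} exponent $C$. Multiplicative constants may depend on $\varepsilon$. A quantity is \emph{negligible} if it is $O(\ell^{-B})$ for every $B$. The sign $\simeq$ denotes equality up to a negligible error, in $L^2$ or in operator norm. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

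From now on all distances on the sphere are multiplied by $\ell$, and derivatives and areas are scaled accordingly. Points are still unit vectors, and $B(x,r)$ is a ball in the scaled distance $d$. Almost surely the nodal set consists of $N-1$ disjoint smooth loops of total length $O(\ell^2)$, and $N\le(\ell+1)^2$. W.o.p.\ $\|f\|_{C^2}\le K$. Up to a negligible term,
\begin{equation}\label{small}
\PP\Big(\min_{B(x,1)}(|f|+|\nabla f|)\le\eta\Big)\la\eta .
\end{equation}
Indeed, this event forces $|f|+|\nabla f|\le CK\eta$ on a disc of radius $\eta$, and the set of such points in $B(x,2)$ has expected area $O(K^3\eta^3)$.

The standard complex harmonics with pole $o$ satisfy the classical bound
\begin{equation}\label{legendre}
\sqrt{4\pi/(2\ell+1)}\,|Y_{\ell m}(y)|\le d(o,y)^{|m|}/|m|!\,.
\end{equation}
So the modes with $|m|>Kr$ make a negligible contribution to $f$ and its derivatives on $B(o,4r)$.

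\section{On the number of long nodal lines}\label{seclong}

In this section we prove Theorem \ref{th2}. We begin with two estimates at the scale of the wavelength.

\begin{lemma}\label{local}
W.o.p.\ every ball of radius $10$ meets at most $K$ disjoint nodal arcs of diameter at least $1$.
\end{lemma}

\begin{proof}
Each such arc crosses a circle of radius $1/4$ about a nearby point of a fixed $1/10$-net. By \eqref{legendre}, the restriction of $f$ to one of these circles is a Laurent polynomial which is w.o.p.\ bounded by $K$ on a fixed annulus. Its modulus at a given point is w.o.p.\ at least $e^{-\sqrt K}$. By Jensen's inequality it has $O(\sqrt K)$ zeros on the circle.
\end{proof}

Let $\{x_i\}$ be a maximal $1$-separated set, and put $B_i=B(x_i,1)$ and $\mu_i(f)=\min_{B_i}(|f|+|\nabla f|)$. For a harmonic $h$ of degree $\ell$, let $\|h\|$ be the Euclidean norm of its coefficients $(a_m)$. The next lemma is proved in Appendix \ref{appB}.

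\begin{lemma}\label{unstable}
Let $o\in\mathcal S^2$ and $K\le R\le\ell/K$. With probability at least $0.9$, simultaneously for all $h$ with $\|h\|\le K$,
$$\#\{x_i\in B(o,R):\ \mu_i(f)\le200\|h\|_{C^1(B_i)}\}\la R^{3/2}.$$
\end{lemma}

Fix $o$ and $K^{10}\le r\le\ell/K^{10}$. A \emph{gate} is a parallelogram
$$\{v:\ |v\cdot e_1|\le b_1,\ |v\cdot e_2|\le b_2\}\subset B(o,K^2r/2),\qquad |e_1|=|e_2|=1,\quad b_1-b_2\ge r/(10K),$$
in normal coordinates about some point. An arc \emph{passes} the gate if it lies in it and joins the two sides $v\cdot e_1=\pm b_1$. The reflection exchanging $e_1$ and $e_2$ maps a gate to its \emph{mirror gate}. An arc passing a gate meets every arc passing the mirror gate, and neither arc contains an endpoint of the other. Both facts persist if the points of the arcs are moved continuously by at most $1$.

\begin{lemma}\label{gate}
W.o.p.\ the number of disjoint nodal arcs passing a given gate is $\la r^{3/4}$.
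\end{lemma}

\begin{proof}
Suppose that $M$ disjoint arcs pass the gate with probability at least $\ell^{-B}$. The same is then true of the mirror gate. By Gaussian isoperimetry, $f$ lies within distance $K$ of each of these two events with probability at least $0.9$. This remains true after removing the exceptional event of Lemma \ref{local}. Hence there are harmonics $f_*,h,h'$ with $\|h\|,\|h'\|\le K$ such that
\begin{itemize}
\item $f_*$ satisfies the conclusion of Lemma \ref{unstable} with $R=K^2r$;
\item $f_*+h$ has disjoint nodal arcs $\gamma_1,\dots,\gamma_M$ passing the gate, and $f_*+h'$ has disjoint nodal arcs $\gamma'_1,\dots,\gamma'_M$ passing the mirror gate;
\item $f_*+h$ and $f_*+h'$ have smooth nodal sets and satisfy the conclusion of Lemma \ref{local}.
\end{itemize}
Call $x_i\in B(o,R)$ unstable if $\mu_i(f_*)\le100(\|h\|_{C^1(B_i)}+\|h'\|_{C^1(B_i)})$. There are $\la r^{3/2}$ unstable points. Let $U_c$ be their $c$-neighbourhood.

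We work in $B(o,R-5)$. Outside $U_1$, the nodal set of $f_*+(1-t)h+th'$, $0\le t\le1$, is smooth and moves with normal speed at most $1/90$. Extend this velocity from the complement of $U_2$ to a smooth vector field of size at most $1/10$. The time-one map $\Phi$ of its flow moves points by at most $1/10$. Outside $U_4$, the nodal set of $(f_*+h')\circ\Phi$ equals that of $f_*+h$.

For all $a,b$ the compact set $\gamma_a\cap\Phi^{-1}\gamma'_b$ is non-empty and contains no endpoint of either arc. If it avoided $\overline{U_4}$ it would be open in $\gamma_a$, hence equal to $\gamma_a$, which is impossible. So for every pair $(a,b)$ some unstable point is within distance $5$ of both $\gamma_a$ and $\gamma'_b$. By Lemma \ref{local}, one point serves at most $K^2$ pairs. Thus $M^2\la r^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemma \ref{local}, a covering argument and a union bound, it suffices to fix $o$ and $r$ as above and to bound the number of disjoint nodal arcs of diameter $r$ in $B(o,3r)$. We use normal coordinates at $o$. On $B(o,K^2r)$ they distort distances by $O(K^{-14}r)$.

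Call an arc \emph{elongated} if its width in some direction is at most $1-1/K$ times its diameter. Consider an elongated arc whose diameter is between $r/2$ and $2r$. Take $e_1$ along a diameter and $e_2$ in a direction of least width. The angle between these directions is at least $c/K$. Rounding the parameters, we see that the arc has a subarc passing one of a fixed family of $K^C$ gates. By Lemma \ref{gate}, it remains to show that every nodal arc of diameter $r$ has an elongated subarc of diameter at least $r/2$.

By continuity, an arc of diameter $\delta$ can be cut into two arcs of equal diameter $\delta'$. Project both onto a direction $e$. The difference between the midpoints of the two projections is an odd continuous function of $e$, so it vanishes for some $e$. In that direction the whole arc has width at most $\delta'$. So if the arc is not elongated, then $\delta'\ge(1-1/K)\delta$. If our claim failed, we could repeat this $\lfloor K/4\rfloor$ times and obtain $2^{\lfloor K/4\rfloor}$ non-overlapping subarcs of diameter at least $r/2$. This contradicts the bound $O(\ell^2)$ for the nodal length.
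\end{proof}

\section{Proof of Theorem \ref{th1}}

\subsection{Gaussian tools and wave packets}
For a contraction $T$ between Hilbert spaces and a function $V$ of a standard Gaussian vector in the first space, put
$$\Gamma(T)V(a)=\E_{a'}V\big(T^*a+(1-T^*T)^{1/2}a'\big).$$
This operator preserves positivity and means, and it contracts every $L^p$. It acts as $T^{\otimes k}$ on the $k$th Wiener chaos. Moreover $\Gamma(ST)=\Gamma(S)\Gamma(T)$ and $\Gamma(T)^*=\Gamma(T^*)$, and projections give conditional expectations \cite{Ja}. We use four facts.
\begin{enumerate}
\item[(G1)] If $\|S\|,\|T\|\le\rho<1$, then $\|\Gamma(S)-\Gamma(T)\|_{2\to2}\le\|S-T\|/(1-\rho)$.
\item[(G2)] If $\E V=0$, then $\sum_i\|\Gamma(T_i)V\|_2^2\le\|\sum_iT_i^*T_i\|\,\|V\|_2^2$.
\item[(G3)] $\|\Gamma(\varepsilon)V\|_2\le\|V\|_{1+\varepsilon^2}$.
\item[(G4)] Let $\xi_1,\dots,\xi_n$ be jointly Gaussian vectors, each standard, whose joint covariance has norm at most $\Lambda$. If $0\le\phi_l\le1$, then $\E\prod_l\phi_l(\xi_l)\le\prod_l(\E\phi_l(\xi_l))^{1/\Lambda}$.
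\end{enumerate}
The first two follow from the action on each chaos. The third is hypercontractivity, and the fourth follows from \cite[Theorem 1]{CDP}.

Let $\Hc$ be the complex space of harmonics of degree $\ell$, and let $k_y\in\Hc$ be the unit zonal harmonic with pole $y$. We realise $f$ as $f(y)=\sqrt2\operatorname{Re}\langle a,k_y\rangle$, where $a$ is a standard complex Gaussian vector in $\Hc$. For $g\in SO(3)$ we write $gV$ for $\Gamma(g)V$, and $dg$ is Haar probability measure.

Let $J_y$ be the self-adjoint generator of rotations about $y$, so that $J_yk_y=0$. Fix a pole $o$ and the standard basis $(e_m)$, with $J_oe_m=me_m$. This embeds $\Hc$ in $\ell^2(\ZZ)$. Put
$$D_y=\ell\sin\angle(o,y),\qquad D(g)=D_{go},\qquad \nu(\theta,m)=\big(\sqrt{\ell^2-m^2}\cos\theta,\sqrt{\ell^2-m^2}\sin\theta,m\big),$$
where $o=(0,0,1)$. A \emph{packet} of width $\sigma\in[1,\ell^{0.9}]$ at $\nu(\theta,m)$, $|m|\le\ell/4$, is a vector $\sum_n\varphi(n)e^{-in\theta}e_n$ whose finite differences satisfy $|\Delta^k\varphi(n)|\le C_{k,B}\,\sigma^{-k}(1+|n-m|/\sigma)^{-B}$ for all $k,B$. It represents a wave travelling along the great circle orthogonal to $\nu$. We call $\theta$ its direction. The next two lemmas are proved in Appendix \ref{appA}.

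\begin{lemma}\label{packet}
Let $\psi$ be a packet of width $\sigma$ at $\nu$, and let $y\in\mathcal S^2$. Up to a negligible error, $\psi$ lies in the spectral subspace $\{|J_y-y\cdot\nu|\le K(\sigma+D_y/\sigma)\}$.
\end{lemma}

\begin{lemma}\label{wigner}
If $|m|,|m'|\le D(g)/10$, then $|\langle ge_{m'},e_m\rangle|\le CD(g)^{-1/2}$.
\end{lemma}

A function $\chi(\theta)$ acts on $\ell^2(\ZZ)$ as the Fourier multiplier that multiplies the sequence $(e^{-in\theta})_n$ by $\chi(\theta)$. We compress it to $\Hc$ when needed. We shall use the following consequence of the rapid decay of Fourier coefficients without comment. Up to negligible errors, a function of $\theta$ that is smooth at scale $p$ changes $m$ by at most $K/p$, and a function of $m$ that is smooth at scale $\sigma$ changes $\theta$ by at most $K/\sigma$.

For $p\in\{\pi/n:n\ge2\}$, choose a smooth partition $\sum_\alpha\chi_\alpha^2=1$ with $\chi_\alpha(\theta)=\chi(\theta/p-\alpha)$ and $\operatorname{supp}\chi\subset[-1,1]$. Other values of $p$ are rounded to this set. Then
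$$\Fc_pa=\big((\chi_\alpha a)_m\big)_{\alpha,m}$$
is an isometry, and the index $(\alpha,m)$ corresponds to the packet $\chi_\alpha e_m$, of width $1/p$, at $\nu(\alpha p,m)$.

Since $\nu(\theta+\pi,-m)=-\nu(\theta,m)$, we consider directions modulo $\pi$. Relative to a reference direction $\theta_*$, the \emph{height} of $\nu(\theta,m)$ is $m$ if $\theta$ is near $\theta_*$, and $-m$ if $\theta$ is near $\theta_*+\pi$. A \emph{cell} is given by a short arc of directions modulo $\pi$ and an interval of heights. A \emph{sector cut-off} of aperture $p$ is a $\pi$-periodic multiplier $0\le B(\theta)\le1$, smooth at scale $p$ and supported within $O(p)$ of one direction.

\subsection{Reduction to one scale}\label{secred}
Let $Q$ be the projection onto the chaoses of order at least $4$. The function $N$ is even. By Schur's lemma its second chaos is a multiple of $\|f\|^2-\E\|f\|^2$. This multiple is zero, because $N$ is independent of $\|f\|$. So $N-\E N=QN$, an instance of Berry's cancellation. Put $\rho=1-\ell^{-100}$. By \eqref{small}, $\|N-\Gamma(\rho)N\|_2=O(1)$. The factor $\rho$ will allow us to apply (G1) to negligible changes of operators.

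Take a regularly shaped triangulation of mesh $\ell^{-A}$, where $A=10^5$, and rotate it at random. The edges whose endpoints have opposite signs form \emph{loops}, which we orient with the positive sign on the left. Let $\mathcal E$ be the event that $\|f\|_{C^2}\le K$, that $|f|+|\nabla f|\ge\ell^{-A/10}$ everywhere, and that the conclusion of Theorem \ref{th2} holds with $\varepsilon/2$. Then $\PP(\mathcal E^c)=O(\ell^{-2000})$. On $\mathcal E$, the gradient lines of $f$ give a homeomorphism between the nodal set and the zero set of the piecewise linear interpolant, and it moves points by $o(1)$. In particular there are $N-1$ loops.

Give the edges independent uniform labels. The \emph{leader} of a loop is its edge of least label, and its \emph{radius} is its largest distance from the leader. Let $r_0=K^{1000}$. For $r\in\{r_0,2r_0,4r_0,\dots\}$ with $r\le\pi\ell$, mark each edge independently with probability $r^{-3/4}$. Let $V_r$ be the number of loops with radius in $(r,2r]$ whose leader is marked and lies in $B(o,r)$, truncated at $K^2$. Put
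$$Y_r=\E[V_r\mid f].$$
On $\mathcal E$, the truncation has a negligible effect. Let $Y_0$ be the conditional expectation of the number of loops of radius at most $r_0$ with leader in $B(o,r_0)$, truncated at $Cr_0^2$. By the Faber--Krahn inequality this truncation has no effect on $\mathcal E$. Averaging over the position of $o$ gives
\begin{equation}\label{scales}
N-1=c_0\int gY_0\,dg+\sum_rc_r\int gY_r\,dg+O_{L^2}(1),\qquad c_0\le\ell^2,\quad c_r\le C\ell^2r^{-5/4}.
\end{equation}
Define the seminorm
$$[V]=\Big\|Q\int gV\,dg\Big\|_2,\qquad\text{so that}\qquad [V]^2=\int\langle QV,gV\rangle\,dg .$$

There are polynomially many vertices, so a negligible perturbation of $f$ w.o.p.\ changes none of their signs. By \eqref{legendre},
\begin{equation}\label{carried}
Y_r\simeq\Gamma(\one_{|m|\le Kr})Y_r,
\end{equation}
and the same holds for $Y_0$ with $r_0$ in place of $r$. Lemma \ref{wigner} therefore gives
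$$[Y_0]^2\la\int\min(1,D(g)^{-2})\,dg\la\ell^{-2}.$$
In view of \eqref{scales}, Theorem \ref{th1} follows from the next proposition.

\begin{proposition}\label{main}
For every $r$ we have $[\Gamma(\rho)Y_r]\la r^{5/4}/\ell$.
\end{proposition}

Large $r$ are easy. Let $P=\one_{|m|\le Kr}$. By Schur's lemma, $\int gPg^{-1}dg\le CKr/\ell$. By (G2), every centred invariant function $F$ satisfies $\|\Gamma(P)F\|_2^2\le CK(r/\ell)\|F\|_2^2$. By \eqref{carried} and duality, $[Y_r]^2\la r/\ell$, which suffices when $r\ge\ell^{2/3}/K$. So from now on
$$K^{1000}\le r\le\ell^{2/3}/K,\qquad Y=Y_r,\quad V=V_r .$$
Note that $0\le Y\le K^2$ and that $Y$ is invariant under rotations about $o$.

\subsection{Decomposition according to directions and heights}
Let $\theta_0=\pi/n_0$, where $n_0=\lceil\sqrt r\rceil$, and let $\Fc=\Fc_{\theta_0}$. Expand $\Gamma(\Fc)Y=Y(\Fc^*\xi)$ in Hermite monomials of the Gaussian variables $\xi_{\alpha,m}$. Each monomial has a finite multiset of indices $(\alpha_i,m_i)$. A diagonal operator $u$ acts on it, through $\Gamma(u)$, by the factor $\prod_iu(\alpha_i,m_i)$. We split $\Gamma(\rho)Y-\E Y$ by applying to the monomials a partition of unity with non-negative weights, and then applying $\Gamma(\rho\Fc^*)$.

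For $0\le\alpha<n_0$, say that a monomial has \emph{class} $\alpha$ if, modulo $n_0$, all the $\alpha_i$ lie in $\{\alpha,\alpha+1,\alpha+2\}$ and one of them equals $\alpha$. The non-constant monomials with no class contribute a function $Y^\flat$.

Consider a monomial of class $\alpha$, and let $x_i=\pm m_i$ be its heights relative to $\alpha\theta_0$. Let $\eta$ be smooth and non-decreasing, with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$, and put $\bar\eta=1-\eta$. For $\kappa\in\ZZ$ define
\begin{align*}
\mathrm{lo}_{s,\kappa}&=\prod_i\eta(x_i/s-\kappa)-\prod_i\eta(x_i/s-\kappa-1),\\
\mathrm{hi}_{s,\kappa}&=\prod_i\bar\eta(x_i/s-\kappa-1)-\prod_i\bar\eta(x_i/s-\kappa).
\end{align*}
Each family is a partition of unity. The first weight vanishes unless $\min x_i\in[\kappa s,(\kappa+2)s]$, and the second vanishes unless $\max x_i$ lies in that interval. Put
$$W_s=\sum_{\kappa'\le\kappa+10}\mathrm{lo}_{s,\kappa}\mathrm{hi}_{s,\kappa'}.$$
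This equals $1$ if $\max x_i-\min x_i\le8s$, and $0$ if $\max x_i-\min x_i\ge12s$. With $s_0=r^{3/4}$ we get
$$1=W_{s_0}+\sum_{s\in\{s_0,2s_0,4s_0,\dots\}}W_{2s}(1-W_s).$$
Expand each term into products of weights. The functions arising from $W_{s_0}$ are the \emph{narrow pieces}, of scale $s=s_0$. The functions arising from $W_{2s}(1-W_s)$ are the \emph{wide pieces} of scale $s$. Every piece contains a factor $\mathrm{lo}_{s,\kappa}\mathrm{hi}_{s,\kappa'}$, and for wide pieces $11\le\kappa'-\kappa\le25$.

By \eqref{carried}, the pieces with $s>Kr$ or $|\kappa|s>CKr$ have negligible sum, and we discard them. Write
$$L=r/s .$$
There remain $\la L/\theta_0$ pieces of scale $s$. They have the following properties, by construction.
\begin{enumerate}
\item[(P1)] Each piece has the form $Z=\sum_{i\le32}\pm\Gamma(T_i)Y$ with $T_i=\rho\Fc^*u_i\Fc$. Here $u_i$ is diagonal, is smooth in $m$ at scale $s$, and is supported in the cell with directions $\alpha\theta_0+O(\theta_0)$ and heights in $[\kappa s,(\kappa'+2)s]$. In particular $|Z|\la1$.
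\item[(P2)] The terms in (P1) can be matched in pairs of opposite signs whose $u_i$ agree at heights outside $[\kappa s,(\kappa+2)s]$. They can also be matched in this way with $\kappa'$ in place of $\kappa$.
\item[(P3)] The pieces are centred, and $\|Y^\flat\|_2^2+\sum_Z\|Z\|_2^2\le\|Y\|_2^2\la1$.
\end{enumerate}

\subsection{Estimates for the pieces}
The four lemmas of this subsection are proved in Section \ref{aux}.

\begin{lemma}\label{flat}
$[Y^\flat]\la r^{5/4}/\ell$.
\end{lemma}

Fix a piece $Z$ of scale $s$. Let $D$ run over the numbers $2^ks/\theta_0\le2\ell$, $k\ge0$. The \emph{block} of $D$ is the set $\{g:D/2<D(g)\le D\}$, with the lower bound omitted when $k=0$. Put
$$p=\max(s/D,K^2/s)\le\theta_0 .$$
Choose $O(\theta_0/p)$ directions $\theta_j$, spaced by $p$, that cover the directions of the cell of $Z$ with a margin $C\theta_0$. Let $B_j$ be a sector cut-off of aperture $p$ which equals $1$ within a large constant times $p$ of $\theta_j$. Put
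$$Z_j=\Gamma(B_j)Z,\qquad \nu_j=\nu(\theta_j,\kappa s).$$
Let $\tau^j_z$ be the rotation about $\nu_j$ through the angle $z/\ell$. The first lemma says that $Z$ and $gZ$ interact through a single pair of sectors.

\begin{lemma}\label{average}
There are subsets $\Gc_{jj'}=\Gc_{j'j}^{-1}$ of the block such that $\langle QZ,gZ\rangle\simeq\langle QZ_j,gZ_{j'}\rangle$ on $\Gc_{jj'}$, and $\langle QZ,gZ\rangle\simeq0$ on the rest of the block. For every $\Psi\ge0$,
$$\int_{\Gc_{jj'}}\Psi(g)\,dg\le C\,\frac{Dp^2}{\ell^2}\,\sup_g\int_0^D\Psi(g\tau^{j'}_z)\,dz .$$
\end{lemma}

The next two lemmas use the fact that $Y$ counts loops. One says that the functions $Z_j$ are small in $L^1$. The other says that their large values do not persist under translation.

\begin{lemma}\label{Lone}
For every $s$ and $D$ we have $\sum_Z\sum_j\|Z_j\|_1\la L^{13/8}$, where $Z$ runs over the wide pieces of scale $s$.
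\end{lemma}

\begin{lemma}\label{occ}
Let $Z$ be a wide piece, $D\le Ks^2$ and $\lambda=L^{-13/8}$. For every $j$, with probability $1-O(\ell^{-100})$,
$$\int_0^D\min\big(|\tau^j_zZ_j|/\lambda,1\big)\,dz\la r^{3/2}.$$
\end{lemma}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Proposition \ref{main}]
Put $\zeta_j=\|\Gamma(\varepsilon)Z_j\|_2$. Put $E_j=\|Z_j\|_2^2$ if $Z$ is narrow, and $E_j=\|Z_j\|_2^2+\lambda\|Z_j\|_1$ if $Z$ is wide. We claim that
\begin{equation}\label{piece}
[Z]^2\la\ell^{-2}\sum_D\Big\{s^2\Big(\sum_j\zeta_j\Big)^2+s\,\theta_0\,r^{3/2}\sum_jE_j\Big\}+\ell^{-50}.
\end{equation}

First let $D>Ks^2$, so that $p=K^2/s$. Up to a negligible error, $Z_j$ depends on $O(s)$ coordinates $a_m$, all with $|m|\le CKr$. By Lemma \ref{wigner}, the corresponding block of $g$ has norm $O(s/\sqrt D)=o(1)$. Only chaoses of order at least $4$ occur, so
$$|\langle QZ_j,gZ_{j'}\rangle|\le Cs^4D^{-2}\zeta_j\zeta_{j'}$$
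up to a negligible error. By Lemma \ref{average}, this gives the first term of \eqref{piece}.

Now let $D\le Ks^2$, so that $Dp\la s$. Subtracting the chaoses of order at most $3$, we have
$$|\langle QZ_j,gZ_{j'}\rangle|\le\E|Z_j\cdot gZ_{j'}|+C\zeta_j\zeta_{j'}.$$
The last term again gives the first term of \eqref{piece}. If $Z$ is narrow, then $D\le Kr^{3/2}$ and the expectation is at most $E_j+E_{j'}$. If $Z$ is wide, we use the elementary inequality
$$|xy|\le(x^2+\lambda|x|)\min(|y|/\lambda,1)+(y^2+\lambda|y|)\min(|x|/\lambda,1).$$
We apply Lemmas \ref{average} and \ref{occ} to each of the two terms, replacing $g$ by $g^{-1}$ in the second. In both cases
$$\int_{\Gc_{jj'}}\E|Z_j\cdot gZ_{j'}|\,dg\la\frac{Dp^2}{\ell^2}\,r^{3/2}(E_j+E_{j'})+\ell^{-90}.$$
There are $O(\theta_0/p)$ values of $j$, so \eqref{piece} follows.

We now take square roots and sum over the narrow pieces, or over the wide pieces of one scale, for a fixed $D$. By (G2) and (P3), $\sum_{Z,j}\|Z_j\|_2^2\la1$. Together with Lemma \ref{Lone}, this gives $\sum_{Z,j}E_j\la1$. By Cauchy--Schwarz, the second term of \eqref{piece} contributes
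$$\la\ell^{-1}\big(L\theta_0^{-1}\cdot s\theta_0r^{3/2}\big)^{1/2}=r^{5/4}/\ell .$$

The first term contributes $(s/\ell)\sum_{Z,j}\zeta_j$. For narrow pieces there are $\la L/p\le r$ pairs $(Z,j)$, so this is $\la s_0\sqrt r/\ell=r^{5/4}/\ell$. For wide pieces, (G3) and the bound $|Z_j|\la1$ give $\zeta_j\la\|Z_j\|_1+\ell^{-10}$. By Lemma \ref{Lone} the contribution is $\la rL^{5/8}/\ell\le r^{5/4}/\ell$.

There are $O(\log^2\ell)$ pairs $(s,D)$. Adding Lemma \ref{flat} proves the proposition, and with it Theorem \ref{th1}.
\end{proof}

\section{Proofs of auxiliary lemmas}\label{aux}

\subsection{Averaging over rotations}
Let $\psi,\psi'$ be packets of width $s/K$ at $\nu,\nu'$. Apply Lemma \ref{packet} with the poles $o$ and $go$. It shows that $\langle\psi,g\psi'\rangle$ is negligible unless
$$|y\cdot(\nu-g\nu')|\le2s+K^2(D_y+D_{g^{-1}y})/s\qquad\text{for all }y .$$
If $D(g)\le D\le2\ell$ and $p=\max(s/D,K^2/s)$, this implies
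\begin{equation}\label{link}
|\nu-g\nu'|\le C\ell p,\qquad |o\cdot(\nu-g\nu')|+|go\cdot(\nu-g\nu')|\le CDp .
\end{equation}
We say that $g$ \emph{links} $\nu$ and $\nu'$ if \eqref{link} holds. If $go$ has spherical coordinates $(\vartheta,\varphi)$, then
\begin{equation}\label{dot}
go\cdot\nu(\theta,m)=m\cos\vartheta+D(g)\sqrt{1-m^2/\ell^2}\,\cos(\theta-\varphi),\qquad go\cdot g\nu(\theta',m')=m'.
\end{equation}

\begin{proof}[Proof of Lemma \ref{flat}]
Take $s=Kr$ and $D=\max(D(g),s)$. We have $Y^\flat\simeq\Gamma(u)Y^\flat$, where $u$ is a smooth cut-off to $|m|\le3s$. By \eqref{dot}, linked pairs with $m,m'=O(s)$ have $\theta$ within $O(p)$ of $\varphi+\pi/2$ modulo $\pi$. The same holds for $\theta'$ and the azimuth of $g^{-1}o$. Expanding in packets, we get $ugu\simeq uBgB'u$, where $B,B'$ are sector cut-offs of aperture $p$ about these two directions. By (G1), up to a negligible error,
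$$|\langle QY^\flat,gY^\flat\rangle|\le\|\Gamma(B)Y^\flat\|_2\,\|\Gamma(B')Y^\flat\|_2 .$$
If $D\ge K^2r^{3/2}$, then $p=o(\theta_0)$. The support of $B$ then meets at most three consecutive $\chi_\alpha$ modulo $n_0$, so $\Gamma(B)Y^\flat\simeq0$. For smaller $D$, the two azimuths are uniformly distributed given $D(g)$. By (G2), the right side has mean $\la p\la r/D$. Integrating over $D\le K^2r^{3/2}$ gives $[Y^\flat]^2\la r^{5/2}/\ell^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{average}]
Let $\Omega$ be the cell of $Z$, enlarged by a constant factor. Up to negligible errors, $T_i$ and $T_iB_j$ annihilate the packets of width $s/K$ located outside $\Omega$. Let $\Gc_{jj'}$ consist of the $g$ in the block that link some $\nu,\nu'\in\Omega$ whose directions are within $p$ of $\theta_j$ and $\theta_{j'}$. If $g$ links no pair in $\Omega$, then $T_igT_{i'}\simeq0$, and so $\langle QZ,gZ\rangle\simeq0$.

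For a given $g$, the directions of all linked $\nu\in\Omega$ lie in one arc of length $O(p)$ modulo $\pi$. For the first block this is trivial, since $p=\theta_0$. For the other blocks, note that $\Omega$ consists of two small antipodal sets. If $\nu$ lies in the first of them, then $g$ determines which one contains $\nu'$. By \eqref{link} and \eqref{dot}, $\cos(\theta-\varphi)$ then lies in an interval of length $O(p)$ about a number of size $O(Kr/D)=o(1)$. This proves the claim, and the same holds for $\nu'$. Hence $T_igT_{i'}\simeq T_iB_jgB_{j'}T_{i'}$ on $\Gc_{jj'}$, and (G1) gives the first assertion.

Let $g\in\Gc_{jj'}$. By \eqref{dot}, the relations \eqref{link} remain true, with a larger constant, when $\nu$ and $\nu'$ are replaced by $\pm\nu_j$ and $\pm\nu_{j'}$. So $\pm g\nu_{j'}$ has direction $\theta_j+O(p)$ and third coordinate $\kappa s+O(Dp)$. These conditions describe a fraction $O(Dp^2/\ell)$ of the sphere $|\nu|=\ell$. The fibres of the map $g\mapsto g\nu_{j'}$ are the circles $\{g\tau_z^{j'}\}$, with measure $dz/(2\pi\ell)$. On each fibre, the condition $D(g\tau^{j'}_z)\le D$ confines $z$ to $O(1)$ intervals of length $D$.
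\end{proof}

\subsection{Following a loop across strips}\label{secprot}
Fix a direction $\theta_*$ and a number $b\in[r^{3/4}/K^4,Kr]$. Fix also disjoint intervals of length $b$ in $[-K^2r,K^2r]$, called \emph{gaps}. Write $a=\Fc^*\xi$, where now $\Fc=\Fc_{K^2/b}$. The \emph{cone} consists of the indices with $|m|\le K^2r$ whose direction is within $b/(K^2r)$ of $\theta_*$.

There is one \emph{player} for each interval between consecutive gaps, possibly empty, and one for each of the two unbounded intervals. A player owns the variables of the cone whose heights lie in its interval. All other variables, including those in the gaps, are \emph{public}. So are the triangulation, the labels and the marks.

Define the height of a point $y\in B(o,4r)$ to be $h(y)=-y\cdot\nu(\theta_*,0)$. A packet of the cone at $\nu$, of height $x$, has $|y\cdot\nu|=|x-h(y)|+o(b)$. By Lemma \ref{packet}, it is negligible at $y$ unless $|x-h(y)|\le b/10$. At each vertex, we omit these negligible terms from $f$. W.o.p.\ this changes no sign. Each player can compute the resulting signs at all heights within $0.8b$ of its interval.

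The players compute $V$ as follows. A token starts from each marked edge of a loop in $B(o,r)$, and is held by the player nearest to it in height. The token moves along the loop. It is destroyed when it meets a smaller label or gets further than $2r$ from its starting point. If it returns after having been further than $r$, its holder adds one to its tally. When the token gets further than $0.7b$ in height from the interval of its holder, the holder passes it across the gap by sending a \emph{record}. The record contains the initial edge, the current edge, the number of steps made, and one bit saying whether the distance has exceeded $r$. So it has $O(\log\ell)$ bits. Each player sends only its first $\ell^{10}$ records, ordered by number of steps and then by initial edge.

Divide the players into \emph{groups} of consecutive players. The variables in a gap inside a group may be regarded either as public or as owned by the group. The \emph{transcript} $\Pi$ consists of the sets of records sent between groups, together with the total tally of each group, truncated at $K^2$. Let $\Pi_t$ be the part of $\Pi$ involving the group $t$. We write $H$ for entropy and $I$ for mutual information.

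\begin{lemma}\label{protocol}
\begin{enumerate}
\item[(a)] Given the public data, each level set of $\Pi$ is a product of conditions on the variables of the separate groups. The condition for the group $t$ is determined by $\Pi_t$.
\item[(b)] $H(\Pi_t)\la(r/b)^{1/4}$.
\item[(c)] The total tally $\widehat V$, truncated at $K^2$, equals $V$ with probability $1-O(\ell^{-2000})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition in (a) is that the group, given the prescribed incoming records, produces the prescribed outgoing records and tally. An outgoing record depends only on incoming records with fewer steps. By induction on the number of steps, the true transcript is the only one that satisfies all these conditions.

Suppose that $\mathcal E$ holds and that no sign was changed. A token is passed only at the last edge of a minimal arc that goes from depth $0.5b$ to depth $0.7b$ in a gap. For a given gap and sense of crossing, these arcs are disjoint. By Theorem \ref{th2} their number is $\la(r/b)b^{3/4}$.

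An edge that lies $k$ steps before a given edge sends a token to it with probability at most $r^{-3/4}/k$, since it must be marked and have the least label on the way. So the expected number of records at one gap is
$$\la(r/b)\,b^{3/4}\,r^{-3/4}=(r/b)^{1/4}.$$
The number of tokens reaching an edge is at most the number of successive minima in a sequence of independent labels, which is w.o.p.\ less than $\ell$. So w.o.p.\ the limit of $\ell^{10}$ records is not reached, and (c) follows. Because of this limit, the exceptional events add $o(1)$ to the expected number of records. This gives (b).
\end{proof}

\subsection{Proof of Lemma \ref{Lone}}
\begin{lemma}\label{twoparty}
Let $U=(U_k)$ and $U'=(U'_k)$ be finite families of random variables, all independent. Let $\Pi$ be a finite-valued function of $(U,U')$ whose level sets are products of a condition on $U$ and a condition on $U'$. Let $h_k=h_k(U_k,U'_k)$ be bounded by $1$ and centred in each of its two variables. Then
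$$\Big\|\E\Big[\sum_kh_k\,\Big|\,\Pi\Big]\Big\|_2^2\le4H(\Pi).$$
\end{lemma}

\begin{proof}
Put $F=\sum h_k$, so that $\|F\|_2^2=\sum\|h_k\|_2^2$. Given $\Pi$, the families $U$ and $U'$ are independent. In this conditional product space, let $d_k$ be the martingale differences obtained by revealing $U$ in increasing order. Let $d'_k$ be those obtained by revealing $U'$ in decreasing order. The projections $d_kd'_k$ are orthogonal to each other and to the constants. Also $d_kh_l=0$ for $l<k$, and $d'_kh_l=0$ for $l>k$. Hence
$$\|F\|_2^2\ge\|\E[F|\Pi]\|_2^2+\sum_k\|d_kd'_kh_k\|_2^2 .$$
With $W_k=(\Pi,U_{<k},U'_{>k})$ we have
$$\|d_kd_k'h_k\|_2^2\ge\|h_k\|_2^2-\|\E[h_k|U'_k,W_k]\|_2^2-\|\E[h_k|U_k,W_k]\|_2^2 .$$
Since $h_k$ is centred in $U_k$, the quantity $|\E[h_k|U'_k,W_k]|$ is at most the $L^1$ distance between the law of $U_k$ given $W_k$ and its unconditional law. By Pinsker's inequality, its mean square is at most
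$$2I(U_k;W_k)=2I(U_k;\Pi\mid U_{<k}).$$
These terms sum to at most $2H(\Pi)$. The terms $\E[h_k|U_k,W_k]$ are treated in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lone}]
We use Section \ref{secprot} with $b=s$. To each pair $(Z,j)$ attach the cell with directions $\theta_j+O(p)$ and heights in $[(\kappa-1)s,(\kappa'+3)s]$. Each of these cells meets $O(1)$ others. We can therefore divide the pairs into $\la L$ families such that, within a family, the cells are disjoint, lie in one cone, and have the same $\kappa$ modulo $100$.

Fix a family. Take the gaps $[(\kappa+5)s,(\kappa+6)s]+50s\ZZ$, and let each group be a single player. Let $U$ and $U'$ be the variables of the two sets of alternate players. In every cell, the heights within $s$ of $[\kappa s,(\kappa+2)s]$ then belong to $U$, and those within $s$ of $[\kappa's,(\kappa'+2)s]$ belong to $U'$. There are $\la L$ players, so $H(\Pi)\la L^{5/4}$ by Lemma \ref{protocol}.

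By (P1),
$$\|Z_j\|_1=\E[hV],\qquad h=\sum_i\pm\Gamma(\Fc T_iB_j)\operatorname{sign}Z_j .$$
We have $|h|\le32$. By (G1), $h$ depends only on the variables in the cell of $(Z,j)$, up to a negligible error. By (P2) and (G1), its average over $U$ is negligible, and so is its average over $U'$. After a negligible change, $h$ is therefore a bounded function of the variables in its cell which is centred in $U$ and in $U'$.

Apply Lemma \ref{twoparty} conditionally on the public data, and use Lemma \ref{protocol}(c). The sum of $\|Z_j\|_1$ over the family is $\la H(\Pi)^{1/2}+\ell^{-100}\la L^{5/8}$. Summing over the families proves the lemma.
\end{proof}

\subsection{A pointwise majorant}
We use the squared Hellinger distance $\Hel(P,P')=\int(\sqrt{dP}-\sqrt{dP'})^2\le2$. It is convex, decreases under maps, and is at most the relative entropy.

Suppose that probability measures $P_S$, indexed by the subsets of a finite set, satisfy $dP_S=\prod_{t\in S}g_t\,dP_\emptyset$. Then
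\begin{equation}\label{jayram}
\Hel(P_S,P_\emptyset)\le4\sum_{t\in S}\Hel(P_{\{t\}},P_\emptyset).
\end{equation}
We recall the proof from \cite{J}. For disjoint sets $S_1,\dots,S_n$ with $n$ even,
$$\sum_{i<i'}\Hel(P_{S_i\cup S_{i'}},P_\emptyset)=\sum_{i<i'}\Hel(P_{S_i},P_{S_{i'}})\le n\sum_i\Hel(P_{S_i},P_\emptyset).$$
So we can merge the sets in pairs while increasing $\sum_i\Hel(P_{S_i},P_\emptyset)$ by a factor of at most $n/(n-1)$. Add empty sets to make $n$ a power of $2$, iterate, and use $\prod_{k\ge1}(1-2^{-k})^{-1}<4$.

For two indices we also have
\begin{equation}\label{mixed}
\|P_{\{1,2\}}-P_{\{1\}}-P_{\{2\}}+P_\emptyset\|_1\le8\Hel(P_{\{1\}},P_\emptyset)+8\Hel(P_{\{2\}},P_\emptyset).
\end{equation}
Indeed, the density $(g_1-1)(g_2-1)$ has mean zero, and its negative part is at most $4(\sqrt{g_1}-1)^2+4(\sqrt{g_2}-1)^2$.

\begin{lemma}\label{major}
Let $Z$ be a wide piece of scale $s$. Let $r^{3/4}/K^3\le w\le s/K$ and $1\le q\le s/w$, and let $B$ be a sector cut-off of aperture $p'\in[K^3/w,C\theta_0]$. There are $O(s/w)$ intervals $I_k\subset[-CKr,CKr]$, of length $O(w)$ and spaced by $w$. They form $O(q)$ groups $t$, each of which has order $s/(qw)$ consecutive members and union $I_t$. There are also a set $G\subset\ZZ$ and functions $0\le\phi_k,\phi_t\le C$ of $a$, depending on auxiliary randomness, with the following properties.
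\begin{enumerate}
\item[(a)] $|\Gamma(B)Z|\le CK^2\sum_t\phi_t$ up to an error $O(\ell^{-900})$ in $L^2$. Also $\phi_t\le4\sum_{k\in t}\phi_k$ up to a negligible error.
\item[(b)] $\phi_k$ depends only on the $a_m$ with $m\in G\cup\pm I_k$, and $\phi_t$ only on those with $m\in G\cup\pm I_t$.
\item[(c)] Averaged over the auxiliary randomness, $\E\phi_k$ and $\E\phi_t$ are $\la\beta$, where $\beta=(r/w)^{5/4}p'$.
\item[(d)] $G=\bigcup_k\pm G_k$, where the $G_k\subset I_k$ are independent random intervals with $\sum_k\E\one_{\pm G_k}\le C/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The protocol.} Put $b=w/K$. Cover $[(\kappa-1)s,(\kappa'+3)s]$ by consecutive intervals of length $w$. Cut each into $K$ equal parts, and choose one part at random as a gap. Call the gap nearest to $(\kappa+5)s$ the \emph{middle gap}. Group the players as in the statement, with the middle gap lying between two groups.

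Let $\omega$ be the family of variables in the cell that has this range of heights and has directions within $Cp'$ of the support of $B$. A cone contains a number $n$ of disjoint rotated copies of this cell, with $1/n\la rp'/w$. We position the cone at random, so that our cell is a uniformly chosen one of these copies.

Let $\omega_G$, $\omega_k$ and $\omega_t$ be the parts of $\omega$ that lie in the gaps, belong to the player $k$, and belong to the players of the group $t$. Let $\omega_-$, $\omega_0$ and $\omega_+$ be the parts below, in and above the middle gap. We use three transcripts:
\begin{itemize}
\item $\Pi^0$ has two groups, separated by the middle gap, which own their internal gaps;
\item $\Pi^1$ has the groups $t$, and all gaps are public;
\item $\Pi^2$ has single players as groups, and all gaps are public.
\end{itemize}
Let $P^i[\,\cdot\,]$ be the joint law of $\Pi^i$ and of its public data other than $\omega$, conditioned on the indicated part of $\omega$. The data described by $P^i$ are a function of those described by $P^{i+1}$. By Lemma \ref{protocol}(a), once the public part of $\omega$ is given, conditioning on the parts owned by different groups multiplies the densities. So \eqref{jayram} and \eqref{mixed} apply.

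\emph{Information bounds.} Define
$$\psi_*=\Hel(P^0[\omega_G],P^0[\omega_0]),\quad \psi_t=\Hel(P^1[\omega_G,\omega_t],P^1[\omega_G]),\quad \psi_k=\Hel(P^2[\omega_G,\omega_k],P^2[\omega_G]).$$
The mean of $\psi_t$ is at most the mutual information of $\omega_t$ and $\Pi^1$ given all public data. The $n$ copies of $\omega_t$ are independent. By Lemma \ref{protocol}(a), their mutual informations with $\Pi^1$ sum to at most $H(\Pi^1_t)$. The construction is invariant under rotations about $o$, so averaging over the position of the cone gives
$$\E\psi_t\la(r/b)^{1/4}/n\la\beta .$$
The same argument applies to $\psi_k$ and $\psi_*$. By \eqref{jayram} and the triangle inequality,
\begin{equation}\label{chain}
\Hel(P^0[\omega],P^0[\omega_0])\le2\psi_*+8\sum_t\psi_t,\qquad \psi_t\le4\sum_{k\in t}\psi_k .
\end{equation}
We add $\psi_*$ to $\psi_k$ for one player $k$, and to $\psi_t$ for the group of that player.

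\emph{The majorant.} Let $\E_\pm$ denote conditional expectation given $(\omega_0,\omega_\pm)$, and put
$$\Delta=\E[\widehat V|\omega]-\E_-\widehat V-\E_+\widehat V+\E[\widehat V|\omega_0].$$
By \eqref{mixed}, convexity and \eqref{chain},
$$|\Delta|\le CK^2\sum_t(\E_-+\E_+)\psi_t .$$
Put $S_i=BT_i\Fc^*$. Then $\Gamma(B)Z=\sum\pm\Gamma(S_i)\Gamma(\Fc)Y$. Up to negligible errors, $S_i$ vanishes on the indices outside the cell. So, by Lemma \ref{protocol}(c), we may replace $\Gamma(\Fc)Y$ by $\E[\widehat V|\omega]$ at a cost $O(\ell^{-900})$. By (P2) and (G1), the operator $\sum\pm\Gamma(S_i)$ maps each of the other three terms of $\Delta$ to a negligible function. Hence $|\Gamma(B)Z|\le\sum_i\Gamma(S_i)|\Delta|$ up to the error allowed in (a).

Let $G_k$ be the $b$-neighbourhood of the $k$th gap. Let $I_k$ be a fixed interval of length $O(w)$ that always contains the $2b$-neighbourhood of the heights of $\omega_k$ and of the adjacent gaps. Put
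$$\phi_k=\sum_i\Gamma(\one_{G\cup\pm I_k}S_i)(\E_-+\E_+)\psi_k,$$
and define $\phi_t$ in the same way. The operator $S_i$ changes $m$ by less than $b$, up to a negligible error, so the inserted projections have a negligible effect. Properties (a)--(d) follow.
\end{proof}

\subsection{Proof of Lemma \ref{occ}}\label{secocc}
Write $\tau_z=\tau_z^j$. For an interval $W$ put
$$X(W)=\int_W\min(|\tau_zZ_j|/\lambda,1)\,dz .$$
Let $r^{3/2}\le|W|\le D$, and cut $W$ into $K$ equal intervals $W'$. We show that, with probability $1-O(\ell^{-300})$,
\begin{equation}\label{rec}
X(W)\le C\max_{W'}X(W')+CK^Cr^{3/2}.
\end{equation}
Iterating this $O(1/\varepsilon)$ times, starting from $[0,D]$, proves the lemma.

\emph{Step 1: parameters.} Put $w=|W|^{1/2}/K^3$ and $M=r/w$. Then
$$L\le M\le K^3r^{1/4},\qquad |W|\la r^2/M^2 .$$
We apply Lemma \ref{major} in one of two ways.

(i) If $p\ge K^3/w$, take $B=B_j$ and $q=\lceil M^{9/4}L^{-3/8}r^{-1/2}\rceil$, and put $B^\circ=1$. Here $p\la s/|W|$, so
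$$\beta/\lambda\la M^{13/4}L^{5/8}/r .$$
The requirement $q\le s/w=M/L$ holds because $M^{5/4}L^{5/8}\le K^4r^{15/32}=o(r^{1/2})$.

(ii) If $p<K^3/w$, take $q=1$ and a cut-off $B$ of aperture $K^3/w$ that equals $1$ on the support of $B_j$. Put $B^\circ=B_j$. Here
$$\beta/\lambda\la M^{9/4}L^{13/8}/r .$$

In both cases $Z_j\simeq\Gamma(B^\circ)\Gamma(B)Z$, and
\begin{equation}\label{num1}
|W|\cdot\frac{M}{Lq}\cdot\frac\beta\lambda\la r^{3/2}.
\end{equation}
Indeed, the left side is $\la rM^{9/4}L^{-3/8}/q$ in case (i), and $\la rM^{5/4}L^{5/8}$ in case (ii). If $q>1$, we also have
\begin{equation}\label{num2}
|W|\,q\,(\beta/\lambda)^{1/3}\la r^{7/6}M^{4/3}L^{-1/6}\la r^{3/2}.
\end{equation}

Let $v_t$ be the average of $\min(CK^2\Gamma(B^\circ)\phi_t/\lambda,1)$ over the auxiliary randomness. Let $\mu$ be the random measure on pairs $(z,t)$, $z\in W$, with density $\tau_zv_t$. By Lemma \ref{major}(a) and Markov's inequality, its total mass $|\mu|$ satisfies $X(W)\le|\mu|+1$ with probability $1-O(\ell^{-300})$.

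Fix $n=\lceil400/\varepsilon\rceil$. Call $z_1,\dots,z_n\in W$ \emph{separated} if their mutual distances are at least $|W|/K$. In the products below, each factor has its own independent copy of the auxiliary randomness.

\emph{Step 2: separated points.} We claim that, for separated $z_l$ and arbitrary $k_l$,
\begin{equation}\label{mom1}
\Big(\E\prod_{l\le n}\tau_{z_l}\Gamma(B^\circ)\phi_{k_l}\Big)^{1/n}\la\beta .
\end{equation}
The expectation equals $\E\prod\phi_{k_l}(\xi_l)$, where $\xi_l$ is a standard Gaussian vector indexed by $G^{(l)}\cup\pm I_{k_l}$. The cross-covariances are blocks of $U=B^\circ\tau_{z_{l'}-z_l}B^\circ$. The rows of $B^\circ$ are bounded in $\ell^1$. By Lemma \ref{wigner}, the entries of $U$ with $|m|,|m'|\le CKr$ are therefore $O((K/|W|)^{1/2})=O(K^{-5/2}/w)$. So $\|\one_{\pm I}U\one_{\pm I'}\|\le1/K$ for all intervals $I,I'$ of length $O(w)$ in this range.

We use the matrix Chernoff inequality \cite{T}. If $A_k\ge0$ are independent matrices of size $d$, and $\|A_k\|\le x$ and $\|\sum\E A_k\|\le x$, then
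$$\PP\Big(\Big\|\sum A_k\Big\|\ge ux\Big)\le d\,(e/u)^u\qquad(u\ge e).$$
Take $u=K^{1/4}$ and use Lemma \ref{major}(d). Applied to $A_k=\one_{\pm I}U^*\one_{\pm G_k}U\one_{\pm I}$, the inequality gives $\|\one_GU\one_{\pm I}\|^2\le CK^{-3/4}$ w.o.p., for all such $I$. Applied next to $A_k=\one_GU\one_{\pm G'_k}U^*\one_G$, with $G$ fixed, it gives $\|\one_GU\one_{G'}\|^2\le CK^{-1/2}$ w.o.p. So w.o.p.\ the joint covariance of the $\xi_l$ has norm at most $1+\varepsilon$. Now \eqref{mom1} follows from (G4), Lemma \ref{major}(c) and Jensen's inequality.

\emph{Step 3: points in general position.} Suppose that $q>1$, so that $B^\circ=1$. Let $m_t$ be the centre of $I_t$. Call three points $(z,t)$ \emph{aligned} if there is one vector $\nu$, with $|\nu|=\ell$, such that all three satisfy
\begin{equation}\label{track}
\big||\tau_zo\cdot\nu|-|m_t|\big|\le K^8s/q .
\end{equation}
We claim that, if the $z_l$ are separated and no three of the points $(z_l,t_l)$ are aligned, then
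\begin{equation}\label{mom2}
\Big(\E\prod_{l\le n}\tau_{z_l}v_{t_l}\Big)^{1/n}\la(\beta/\lambda)^{1/3}.
\end{equation}
Let $u_l(m)$ be a cut-off, smooth at scale $s/q$, that equals $1$ on $\pm I_{t_l}$. Put $A_l=\tau_{z_l}u_l\tau_{z_l}^{-1}=u_l(J_{\tau_{z_l}o})$. The relevant joint covariance has norm at most
$$\Big\|\sum_l\tau_{z_l}\one_{G^{(l)}}\tau_{z_l}^{-1}\Big\|+\Big\|\sum_lA_l^2\Big\| .$$
By Step 2, the first term is w.o.p.\ at most $1+\varepsilon$.

For distinct $l,l',l''$, expand $A_{l'}^2$ in packets of width $w$ with pole $\tau_{z_{l'}}o$. By Lemma \ref{packet}, a packet that is not negligible for all three operators would make the three points aligned. Hence $A_lA_{l'}^2A_{l''}\simeq0$. Let $O$ be the block matrix with entries $A_lA_{l'}$ for $l\ne l'$ and with zero diagonal. Then $O^2$ is block diagonal up to a negligible error. Each diagonal block is a sum of positive contractions with negligible pairwise products. So $\|O\|\le1+\varepsilon$, and therefore $\|\sum A_l^2\|\le2+\varepsilon$. Now (G4) with $\Lambda=3+2\varepsilon$ gives \eqref{mom2}.

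A \emph{track} is a set of points $(z,t)$ defined by \eqref{track}, with $K^{10}$ in place of $K^8$ and with $\nu$ in a fixed $1$-net. There are $O(\ell^2)$ tracks, and each contains $\la1$ values of $t$ for each $z$.

The points aligned with two given separated points lie in at most $8$ tracks. To see this, write
$$\tau_zo\cdot\nu=c_0+c_1\cos(z/\ell)+c_2\sin(z/\ell),\qquad c_0=\kappa s\cos\angle(\nu,\nu_j).$$
The amplitude $(c_1^2+c_2^2)^{1/2}$ is comparable to $\ell\sin\angle(\nu,\nu_j)$. The values at the two given points are $O(K^9r)$, so $\sin\angle(\nu,\nu_j)\le CK^{10}r/|W|\le CK^{10}r^{-1/2}$. Hence $c_0=\pm\kappa s+O(K^{21})$. Fix this sign and the signs of the two values. Interpolation then determines $\tau_zo\cdot\nu$ on $W$ up to an error $O(K^9s/q)$, as required.

\emph{Step 4: conclusion.} Fix small constants $0<\delta_2\ll\delta_1\ll n^{-3}$. If some $W'$ has $X(W')\ge\delta_2X(W)$, then \eqref{rec} holds. Suppose that this is not so, and that $X(W)$ exceeds a large constant. By Lemma \ref{major}(a), outside the exceptional event of Step 1 we can decrease the density of $\mu$ so that its sum over $t$ is at most $\min(|\tau_zZ_j|/\lambda,1)$ and its mass is still at least $X(W)-1$. Call the resulting measure $\mu'$. Every $W'$ carries at most a fraction $2\delta_2$ of $\mu'$.

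Suppose first that some track carries a fraction $\delta_1$ of $\mu'$. When $q=1$, we regard the set of all pairs $(z,t)$ as the only track, so this case always occurs. Then $|\mu'|^n$ is at most a constant times the $\mu^{\otimes n}$-measure of the separated $n$-tuples in that track. A group has $O(M/(Lq))$ members. By Lemma \ref{major}(a), \eqref{mom1} and \eqref{num1}, this measure has expectation at most $(CK^Cr^{3/2})^n$ for each track.

Suppose next that no track carries a fraction $\delta_1$ of $\mu'$. Then at least half of the $n$-tuples sampled from $\mu'$ are separated and contain no aligned triple. So $|\mu'|^n$ is at most twice the $\mu^{\otimes n}$-measure of such tuples. By \eqref{mom2} and \eqref{num2}, this measure also has expectation at most $(CK^Cr^{3/2})^n$.

We have $K^{-n}\le\ell^{-400}$. Markov's inequality and a union bound over the tracks now give \eqref{rec}. \qed

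\appendix

\section{Estimates for wave packets}\label{appA}

If $y$ has spherical coordinates $(\vartheta,\phi)$, then
\begin{equation}\label{gen}
J_ye_n=n\cos\vartheta\,e_n+\tfrac12\sin\vartheta\,\big(e^{-i\phi}c_ne_{n+1}+e^{i\phi}c_{n-1}e_{n-1}\big),\qquad c_n=\sqrt{\ell(\ell+1)-n(n+1)} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{packet}]
At a negligible cost, cut off the amplitude $\varphi$ of $\psi$ smoothly to $|n|\le\ell/2$. By \eqref{gen}, the amplitude of $(J_y-y\cdot\nu)\psi$ is a linear combination, with bounded coefficients, of
$$(n-m)\varphi(n),\qquad \big(c_{n'}-\sqrt{\ell^2-m^2}\big)\varphi(n\pm1),\qquad D_y\big(\varphi(n\pm1)-\varphi(n)\big),$$
where $n'\in\{n-1,n\}$. So $(J_y-y\cdot\nu)\psi$ is $\sigma+D_y/\sigma$ times a packet of the same width at $\nu$. Iterating gives
$$\|(J_y-y\cdot\nu)^k\psi\|\le C_k\,\ell\,(\sigma+D_y/\sigma)^k$$
for every $k$. Chebyshev's inequality for the spectral measure of $\psi$ finishes the proof.
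\end{proof}

\begin{proof}[Proof of Lemma \ref{wigner}]
Write $D=D(g)$, which we may assume to be large. The vector $ge_{m'}$ is an eigenvector of $J_{go}$ with eigenvalue $m'$. By \eqref{gen}, after removing phases its coordinates satisfy
$$v_{n+1}=\beta_nv_n-\frac{c_{n-1}}{c_n}v_{n-1},\qquad \beta_n=\frac{2(m'-n\cos\vartheta)}{c_n\sin\vartheta}.$$
For $|n|\le D/10$ we have $|\beta_n|\le1/2$, $\beta_{n+1}-\beta_n=O(1/D)$ and $c_{n-1}/c_n=1+O(1/\ell)$. The quantity
$$F_n=|v_n|^2+|v_{n-1}|^2-\beta_n\operatorname{Re}(v_n\bar v_{n-1})$$
is comparable to $|v_n|^2+|v_{n-1}|^2$, and $F_{n+1}=(1+O(1/D))F_n$. So all the $F_n$ in this range are comparable. Their sum is $O(1)$, so each is $O(1/D)$.
\end{proof}

\section{Proof of Lemma \ref{unstable}}\label{appB}

All sums are over $x_i\in B(o,R)$. Let $P_i$ be the operator on real harmonics with $\langle P_ih,h\rangle=\int_{B(x_i,2)}h^2$. Interior elliptic estimates give $\|h\|^2_{C^1(B_i)}\le C\langle P_ih,h\rangle$. A cap of angular radius $\delta\ge1/\ell$ carries at most a fraction $C\delta$ of the squared $L^2$ norm of an eigenfunction \cite{So}. Hence $\|\sum P_i\|\le CR$.

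Let $R^{-1/2}\le\eta\le1$. Put $\chi_i=\chi(\mu_i(f)/\eta)$, where $\chi$ is Lipschitz and $\one_{[0,1]}\le\chi\le\one_{[0,2]}$. Put $\bar\chi_i=\chi_i-\E\chi_i$. By \eqref{small}, $\E\chi_i\la\eta$. We shall prove that
\begin{equation}\label{fourth}
\E\operatorname{tr}\Big(\sum_i\bar\chi_iP_i\Big)^4\la(\eta R)^4 .
\end{equation}

This implies the lemma. Indeed, with probability at least $0.9$ there are $\la R^{3/2}$ points with $\mu_i\le2R^{-1/2}$, and $\|\sum\chi_iP_i\|\la\eta R$ for all dyadic $\eta$. The number of points with $\eta/2<\mu_i\le\eta$ and $\mu_i\le200\|h\|_{C^1(B_i)}$ is then $\la\eta R/\eta^2\le R^{3/2}$. The number with $1<\mu_i\le200\|h\|_{C^1(B_i)}$ is $\la R$.

To prove \eqref{fourth}, put $\varkappa(x,y)=(1+d(x,y))^{-1/2}$. On $B(o,R+2)$ we have $|P_\ell(x\cdot y)|\le C\varkappa(x,y)$. Hence $|\operatorname{tr}(P_{i_1}\cdots P_{i_4})|\le C\varkappa_\circ$, where $\varkappa_\circ$ is the product of $\varkappa$ around the cycle $x_{i_1},\dots,x_{i_4}$.

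Given four points, choose $d_0\in\{K^{10^u}:0\le u\le6\}$ such that none of their six distances lies in $(d_0,d_0^{10}]$. The points then form $k$ clusters of diameter at most $d_0$, of which $k_1$ are singletons. Let $\varkappa_{ab}$ be the value of $\varkappa$ between representatives of the clusters $a$ and $b$, and put $\varkappa_a=\max_{b\ne a}\varkappa_{ab}$. We claim that
\begin{equation}\label{cluster}
|\E\,\bar\chi_{i_1}\cdots\bar\chi_{i_4}|\la\eta^k\prod_{a\text{ singleton}}\varkappa_a .
\end{equation}

Let $F_a$ be the product of the factors belonging to the cluster $a$. By \eqref{legendre}, after a negligible change $F_a$ is an even function of the vector $\xi_a$ of modes $|m|\le Kd_0$ about its representative. We have $\|F_a\|_{1+\varepsilon}\la\eta$, and $F_a$ is centred if $a$ is a singleton. By Lemma \ref{wigner}, the cross-covariance of $\xi_a$ and $\xi_b$ has trace norm $O(d_0^3\varkappa_{ab})$.

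Multiply these cross-covariances by complex numbers $t_{ab}$ with $|t_{ab}|\le1/x_{ab}$, where $x_{ab}=d_0^4\varkappa_{ab}\le1/d_0$. The joint covariance then differs from the identity by $o(1)$ in trace norm. So the ratio of the joint Gaussian density to the product density is analytic in $t$ and is bounded in $L^{1+1/\varepsilon}$ of the product measure. By H\"older's inequality, $\E\prod F_a$ extends to an analytic function of $t$ on this polydisc, of size $\la\eta^k$.

By Cauchy's estimate, its coefficient of $\prod t_{ab}^{n_{ab}}$ is $\la\eta^k\prod x_{ab}^{n_{ab}}$. Put $n_a=\sum_bn_{ab}$. The coefficient vanishes unless every $n_a$ is even and $n_a>0$ for every singleton. Moreover
$$\prod x_{ab}^{n_{ab}}\le\prod_a(d_0^4\varkappa_a)^{n_a/2}.$$
Summing the series at $t=1$ gives \eqref{cluster}.

It remains to sum over the representatives, since each choice of them corresponds to $\la1$ quadruples. The matrix $(\varkappa(x_i,x_j)^2)$ has row sums $O(R)$ and Hilbert--Schmidt norm $\la R$. Consider a multigraph with $k$ vertices, $e$ edges and at most one cycle in each component. Summing out the leaves and then the cycles, we find that the sum of $\prod_{\text{edges}}\varkappa^2$ over all positions is $\la R^{2k-e}$. For $k\ge2$ this gives
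$$\sum\varkappa_\circ^2\la R^k,\qquad \sum\prod_{a\text{ singleton}}\varkappa_a^2\la R^{2k-k_1}.$$
By Cauchy--Schwarz and \eqref{cluster}, the quadruples with $k=4,3,2$ contribute $\la\eta^4R^4$, $\eta^3R^{7/2}$ and $\eta^2R^3$ to \eqref{fourth}. Those with $k=1$ contribute $\la\eta R^2$. Since $\eta\ge R^{-1/2}$, each of these is at most $(\eta R)^4$. \qed

\end{document}
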